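# A polynomial bound for the torsion of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the torsion subgroup of an elliptic curve over a number field of degree $d$ has order $O_\varepsilon(d^{2+\varepsilon})$, uniformly in the field and the curve. This settles the polynomial bound conjecture. The best previous bounds were exponential in $d$, even for points of prime order.

## 1. Introduction

Let $T(d)$ be the supremum of $\#E(K)_{\rm tors}$ over all number fields $K$ of degree $d$ and all elliptic curves $E/K$. Merel [Me], building on work of Mazur and Kamienny, proved that $T(d)$ is finite. Clark, Cook and Stankewicz [CCS, §1.2] record the folk conjecture that $T(d)=O(d^\alpha)$ for some $\alpha$, and they study CM curves as a tractable special case. We prove the conjecture.

**Theorem.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for every number field $K$ and every elliptic curve $E/K$,*
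$$\#E(K)_{\rm tors}\le C_\varepsilon\,[K:\mathbb Q]^{2+\varepsilon}.$$
*In particular, every non-cuspidal point of $X_1(N)$ has degree $\gg_\varepsilon N^{1/2-\varepsilon}$.*

We do not prove the sharper conjecture $T(d)\ll d\log\log d$ of [CCS], which would be best possible [Br].

### Previous results

For general curves, the best bounds were the following.

- Oesterlé: a prime order $p$ satisfies $p\le(3^{d/2}+1)^2$ (see [DKSS]).
- Parent [Pa1]: a prime power order satisfies $p^k\le129(5^d-1)(3d)^6$.

These bounds rest on the formal immersion method, as does Yap's recent proof of Merel's theorem [Ya].

Polynomial bounds were known for restricted families: $O(d\log d)$ for integral $j$-invariant (Hindry–Silverman [HS]), $O(d\log\log d)$ for CM curves (Clark–Pollack [CP1]), and $O_\varepsilon(d^{1+\varepsilon})$ for $j\in\mathbb Q$ (Bourdon [Bo], improving [CP2]). Derickx and Stoll [DS] obtain a linear bound for prime orders, assuming conjectures on analytic ranks of newforms.

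### Method

Suppose $E(K)_{\rm tors}$ has order $Q$ and exponent $N$. By [HS] we may assume that $j(E)$ is not integral. Let $h$ be its height. The Galois orbit of the corresponding point on a modular curve gives a rational point $D$ of the Jacobian.

1. Let $\Theta$ be a smoothed version of the Hecke operator $\sum_{n\le Q^{1+\delta}}T_n/n$. Its eigenvalues approximate central $L$-values. By Kato's theorem, $\Theta$ nearly annihilates $D$ (§6).
2. We expand the Néron–Tate pairing $\langle\Theta D,D\rangle$. The diagonal terms contribute $\gg dh$ (§4). The other terms contribute at least about $-d^2(h/\sqrt Q+N\log h)$ (§5). This is the main estimate.
3. If $d\le\sqrt Q$, then $h\gg QN/d$ (§4). So the diagonal dominates, contradicting step 1, unless $d$ is nearly as large as $\sqrt Q$.

Several ingredients have classical models. Step 2 is in the spirit of Mumford's gap principle, the Dem'janenko–Manin method, and first-moment proofs of non-vanishing of $L$-values. It uses an interpolation determinant in the sense of Laurent and a zero estimate of Masser–Wüstholz type. Rank zero quotients were used to bound heights on modular curves by Parent [Pa2]. Step 3 uses Runge's method as in Bilu–Parent [BP]. The heat kernel argument in §3 goes back to Elkies.

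**Conventions.** The letter $C$ and all implied constants are absolute unless a subscript says otherwise. The notation $a\ll b$ means the one-sided bound $a\le Cb$. We write $\sigma_0(n)$ and $\sigma_1(n)$ for the number and the sum of the divisors of $n$.

## 2. Set-up

### 2.1. The modular curve

Fix integers $M\mid N$ with $65\mid N$, and put
$$A=\mathbb Z/M\times\mathbb Z/N,\qquad Q=MN.$$
Thus $N\le Q\le N^2$. Let $Y/\mathbb Q$ be the fine moduli curve of pairs $x=(E_x,\ \iota_x:A\hookrightarrow E_x)$, and let $X$ be its smooth compactification.

The geometric components of $X$, which we simply call components, are indexed by the primitive $M$-th roots of unity through the Weil pairing. Over $\mathbb C$, each is the modular curve of the torsion-free group $\Gamma_1(N)\cap\Gamma(M)$. On each component, $j$ has degree
$$m=\tfrac12MN^2\prod_{p\mid N}(1-p^{-2})\asymp QN .$$

For $n$ prime to $N$, let $T_nx$ be the sum of the $\sigma_1(n)$ quotients of $(E_x,\iota_x)$ by subgroups of order $n$. The correspondence $T_n$ sends the component indexed by $\zeta$ to the one indexed by $\zeta^n$.

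### 2.2. Cusps

A cusp $c$ is given by an embedding of $A$ in the torsion $\langle\zeta_N,q^{1/N}\rangle$ of the Tate curve. It is defined over $\mathbb Q(\zeta_N)$. Its width $w_c$ is the order of the image of $A$ in $q^{\mathbb Q}/q^{\mathbb Z}$. Each component covers $X_1(N)$ with degree $M$, so it has at most $Q\sigma_0(N)$ cusps.

For $a\in(\mathbb Z/N)^\times$ and $b\in\mathbb Z/M$, consider the embedding
$$(0,1)\mapsto q^{a/N},\qquad(1,0)\mapsto\zeta q^{b/M}.$$
Exactly one primitive $M$-th root of unity $\zeta$ puts this cusp on a given component. We obtain $M\varphi(N)/2$ distinct cusps on each component, which we call *special*. They have width $N$ and are defined over $\mathbb Q(\zeta_M)$.

Let $v$ be a place of $\mathbb Q$, and let $X_v$ be the complex or Berkovich analytification of $X$ over $\mathbb C_v$. Each cusp $c$ has a disc $U_c\subset X_v$ with coordinate $t_c=q^{1/w_c}$. It is defined by $|q|<1$ if $v$ is finite, and by $|q|<e^{-4\pi}$ if $v=\infty$. These discs are disjoint, and for finite $v$ their union is $\{|j|>1\}$. Put
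$$\ell_v(x)=-\log|t_c(x)|\quad\text{if }x\in U_c,$$
and $\ell_v(x)=0$ if $x$ lies in no $U_c$.

Put $\kappa_\infty=\log N$ and $\kappa_p=-\log|N|_p$, so that $\sum_v\kappa_v=2\log N$. Let $\mathbf 1_\infty$ be $1$ if $v=\infty$ and $0$ otherwise.

### 2.3. Green functions

We use standard potential theory on curves; see [Zh, Th] for the finite places. Our normalization is $dd^c\log|F|=\delta_{\operatorname{div}F}$.

On the $j$-line, let $\nu^1_p$ be the Dirac mass at the Gauss point. Let $\nu^1_\infty$ be a fixed smooth probability measure supported in $1\le|j|\le2$. On each component of $X_v$ put $\nu_v=j^*\nu_v^1/m$, and let $g_v$ be the symmetric Green function determined by
$$dd^cg_v(x,\cdot)=\nu_v-\delta_x,\qquad\int g_v(x,\cdot)\,d\nu_v=0.$$
Put $g_v(x,y)=0$ for points on different components, and extend $g_v$ bilinearly to divisors.

The same definition applies to any finite cover of the $j$-line. On the $j$-line itself it gives
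$$g^1_v(z,z')=\log^+|z|+\log^+|z'|-\log|z-z'|+O(\mathbf 1_\infty).\tag{2.1}$$
For a map $f$ of connected covers of the $j$-line, and for a nonzero rational function $F$, we have
$$g_v(f^*x,y)=g_v(x,f(y)),\tag{2.2}$$
$$g_v(\operatorname{div}F,y)=-\log|F(y)|+\int\log|F|\,d\nu_v.\tag{2.3}$$
Indeed, in each identity both sides have the same Laplacian in $y$ and have mean zero.

### 2.4. Heights

Suppose $f_v$ is a local quantity depending on points defined over a number field $L$. Write
$$\sum\nolimits_v^*f_v=\frac1{[L:\mathbb Q]}\sum_v\ \sum_{\sigma:L\to\mathbb C_v}f_v(\sigma\,\cdot).$$
This does not depend on $L$. For distinct algebraic points $x,y$, put
$$G(x,y)=\sum\nolimits_v^*g_v(x,y).$$
For non-cuspidal $x$ put $\ell(x)=\sum_v^*\ell_v(x)$. Let $h(x)$ be the absolute logarithmic Weil height of $j(x)\in\mathbb P^1$.

Let $J=\operatorname{Pic}^0_{X/\mathbb Q}$, which is geometrically the product of the Jacobians of the components. Let $[x]\in J(\overline{\mathbb Q})\otimes\mathbb R$ be the class of $x-j^*(\infty)/m$, with the pullback taken on the component of $x$. By the Manin–Drinfeld theorem, $[c]=0$ for every cusp $c$. Consequently $T_n[x]=[T_nx]$.

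Let $\langle\ ,\ \rangle$ be the Néron–Tate pairing whose quadratic form is the canonical height attached to twice the theta divisor. Write $\langle x,y\rangle$ for $\langle[x],[y]\rangle$. Different components are orthogonal.

For disjoint divisors of degree zero on one component, $g_v$ is Néron's local symbol. The global pairing of such divisors is therefore $-G$ [Gr, Zh]. Apply this to $x-j^*(z)/m$ and $y-j^*(z')/m$ for general $z,z'\in\mathbb Q$. By (2.1), (2.2) and the product formula, distinct points on one component satisfy
$$\langle x,y\rangle=\frac{h(x)+h(y)+O(1)}m-G(x,y).\tag{2.4}$$
In particular, for every cusp $c\ne x$ on the component of $x$,
$$G(x,c)=\frac{h(x)+O(1)}m.\tag{2.5}$$

## 3. Estimates for the Green functions

**Proposition 3.1.** *At every place, $g_v\ge-C\kappa_v/m$. Hence $G\ge-C(\log N)/m$.*

*Proof.* Work on one component. The function $g_v(x,\cdot)$ is superharmonic off the support of $\nu_v$. By the minimum principle and symmetry, we may assume that both arguments lie in that support.

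*The infinite place.* Write $\nu_\infty=f_\nu\,d\mu$, where $\mu$ is hyperbolic area. Then $0\le f_\nu\ll1/m$. Since $1\le|j(x)|,|j(y)|\le2$, hyperbolic discs of a fixed small radius about $x$ and $y$ are embedded. Let $f_x,f_y$ be smooth radial probability densities on these discs, of $L^2$-norm $O(1)$.

Since $dd^cg_\infty(x,\cdot)\le\nu_\infty$, the mean value inequality in each variable gives
$$g_\infty(x,y)\ge\iint g_\infty\,f_xf_y\,d\mu\,d\mu-O(1/m).$$
Let $\square$ be the positive hyperbolic Laplacian. By the defining properties of $g_\infty$, the double integral equals
$$2\pi\big(\square^{-1}(f_x-f_\nu),f_y-f_\nu\big)=2\pi\int_0^\infty\big(e^{-s\square}(f_x-f_\nu),f_y-f_\nu\big)\,ds.$$
The heat semigroup preserves positivity and mass, so the integrand is at least $-2\|f_\nu\|_\infty$. By Selberg's spectral gap for congruence groups [Se], it is also $O(e^{-3s/16})$. Splitting the integral at $s=\frac{16}3\log m$ proves the bound.

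*A finite place $p$.* By (2.2) it suffices to treat the full level curve, so let $M=N$. Let $S$ be the set of points above the Gauss point, and write $p^k\,\|\,N$. If $k=0$, then $S$ is one point, where $g_p$ vanishes. Assume $k\ge1$.

By [KM, Thm. 13.7.6 and Cor. 12.6.2], the special fibre of the standard model is a reduced union of irreducible Igusa curves. They are indexed by the cyclic subgroups of order $p^k$ in $A$. Thus the points $\xi\in S$ correspond bijectively to such subgroups $L_\xi$, and $\#S=p^{k-1}(p+1)$. A disc $U_c$ has boundary point $\xi$ exactly when $\iota(L_\xi)=\mu_{p^k}$ at $c$. The group $\mathrm{SL}_2(\mathbb Z/N)$ acts transitively on $S$. Hence $\nu_p$ is uniform on $S$, and the cusps attached to each $\xi$ have total width $m/\#S$.

Fix $\xi_0\in S$, and let $L_i\subset L_{\xi_0}$ have order $p^i$. Define modular units
$$u_i=\frac{\Delta(E/\iota L_i,\omega_i)}{\Delta(E,\omega)},\qquad u=\frac{u_k^p}{u_{k-1}},$$
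where the differential $\omega_i$ pulls back to $\omega$. Put $p^{a_i}=\#(L_i\cap L_\xi)$. On a cusp disc attached to $\xi$, the Tate curve gives
$$|u_i|=|p|^{12a_i}\,|q|^{p^{2a_i-i}-1}.$$
So the order of $u$ in $q$ is $-(p-1)$ if $\xi\ne\xi_0$, and is $(p-1)(\#S-1)$ if $\xi=\xi_0$. Letting $|q|\to1$ gives
$$0\le-\log|u(\xi)|=12(pa_k-a_{k-1})\log p\le12p\,\kappa_p.$$

For $\xi\in S$, the function $g_p(\cdot,\xi)$ is constant on each cusp disc. Using the divisor of $u$ just computed and $\int g_p(\cdot,\xi)\,d\nu_p=0$, we get
$$g_p(\operatorname{div}u,\xi)=(p-1)\,m\,g_p(\xi_0,\xi).$$
By (2.3), $g_p(\xi_0,\cdot)$ therefore oscillates by at most $24\kappa_p/m$ on $S$. Its mean is zero, so the bound follows. ∎

**Lemma 3.2.** *Let $x\ne y$ be points of $Y(\mathbb C_v)$ on one component.*

(a) *If $x\in U_c$, then $g_v(x,c)\ge\ell_v(x)-C\kappa_v/m-4\pi\mathbf 1_\infty/w_c$.*

(b) *Let $v=p$ and $y\in U_c$. If $x\in U_c$, then $g_p(x,y)\le-\log|t_c(x)-t_c(y)|+C\kappa_p$. Otherwise $g_p(x,y)\le C\kappa_p$.*

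(c) *Let $v=p$ and $|j(x)|,|j(y)|\le1$. If $u\in\mathcal O(Y)$ is integral over $\mathbb Z_{(p)}[j]$, then $g_p(x,y)\le-\log|u(x)-u(y)|+C\kappa_p$.*

(d) *Let $v=\infty$, and let $\rho$ be the hyperbolic distance from $x$ to $y$. Then*
$$g_\infty(x,y)\le\min(\ell_\infty(x),\ell_\infty(y))+\log^+(1/\rho)+C\log N.$$

*Proof.* For (a), the function $g_v(\cdot,c)+\log|t_c|$ is harmonic on $U_c$. Apply Proposition 3.1 at the boundary.

The divisor $j^*(j(y))-y$ is effective of degree $m-1$. So (2.2) and Proposition 3.1 give
$$g_v(\cdot,y)\le g_v^1(j(\cdot),j(y))+C\kappa_v.\tag{3.1}$$
For $v=p$, it follows that $g_p(\cdot,y)\le C\kappa_p$ on the set $S$ above the Gauss point.

In (b), the function $g_p(\cdot,y)$ is harmonic off $S\cup U_c$, and $g_p(\cdot,y)+\log|t_c-t_c(y)|$ is harmonic on $U_c$. In (c), the function $g_p(\cdot,y)+\log|u-u(y)|$ is subharmonic on the affinoid $|j|\le1$. This affinoid has boundary $S$, and $|u|\le1$ on it. Both claims follow from the maximum principle.

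For (d), cover the complex $j$-line by finitely many fixed discs $\Omega$, so that slightly smaller discs still cover it. Take one to be $|q|<e^{-4\pi}$. Take the others to be images of small hyperbolic discs, each meeting its $\mathrm{SL}_2(\mathbb Z)$-translates only under the stabilizer of its centre. Choose $\Omega$ whose smaller version contains $j(y)$. By (3.1), $g_\infty(\cdot,y)\ll\log N$ outside $j^{-1}\Omega$.

Each component of $j^{-1}\Omega$ is a disc with a coordinate $t$ bounded by $1$, namely $t_c$ or the Poincaré disc coordinate. By the maximum principle, $g_\infty(x,y)\ll\log N$ unless $x$ and $y$ lie in the same disc. In that case
$$g_\infty(x,y)\le-\log|t(x)-t(y)|+C\log N.$$
In a non-cuspidal disc, $|t(x)-t(y)|\gg\rho$. In $U_c$ we have $t=e^{2\pi i\tau/w_c}$ with $\operatorname{Im}\tau>2$, so
$$|t(x)-t(y)|\gg\max(|t(x)|,|t(y)|)\min(1,\rho/w_c).$$
Since $w_c\le N$, this proves (d). ∎

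## 4. Lower bounds for heights

**Lemma 4.1.** *For $x\in Y(\overline{\mathbb Q})$,*
$$\ell(x)\ll\frac{\sigma_0(N)}N\,h(x)+\log N,\qquad\langle x,x\rangle\ge\frac{h(x)}{84}-C\log N.$$

*Proof.* Lemma 3.2(a) and Proposition 3.1 give $\ell_v(x)\le\sum_cg_v(x,c)+C\kappa_v$. Sum over $v$, and use (2.5) and the bound $Q\sigma_0(N)$ for the number of cusps. This gives the first inequality.

For the second, let $f$ be the natural map from the component of $x$ to $X_1(13)$. That curve has genus $2$, and $j$ has degree $84$ on it. So on $X_1(13)$, the functions $z\mapsto\langle z,z\rangle$ and $h$ are heights attached to divisors of degrees $4$ and $84$. Comparison of heights on this fixed curve gives $\langle z,z\rangle\ge\frac3{84}h(z)-C$.

The map $f$ is étale on $Y$. So $f^*(f(x))=x+Z$, where $Z$ consists of $m/84-1$ other points with the same $j$-invariant. By (2.4) and Proposition 3.1, $\langle Z,x\rangle\le\frac2{84}h(x)+C\log N$. The projection formula gives
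$$\langle x,x\rangle=\langle f(x),f(x)\rangle-\langle Z,x\rangle,$$
which proves the claim. ∎

**Proposition 4.2.** *Let $x\in Y(K)$, where $d=[K:\mathbb Q]\le\sqrt Q$. If $j(x)$ is not an algebraic integer and $Q$ is sufficiently large, then $h(x)\gg QN/d$.*

*Proof.* Suppose first that a cusp $c$ is defined over a number field $L\supset K$, and that $x\in U_c$ at a finite place $\mathfrak p\mid p$ of $L$. Over an extension of $L_{\mathfrak p}$ of degree at most $2$, the curve $E_x$ is a Tate curve. The image of $A$ in its component group has order $w_c$, so $\operatorname{ord}_{\mathfrak p}q\ge w_c/2$.

If $e$ is the ramification index of $\mathfrak p$, then at least $e$ embeddings $L\to\mathbb C_p$ induce $\mathfrak p$. At each of them $\ell_p(x)\ge(\log p)/(2e)$. By Lemma 3.2(a), Proposition 3.1 and (2.5),
$$h(x)\ge\frac{m\log2}{2[L:\mathbb Q]}-C\log N.\tag{4.1}$$
As $j(x)$ is not integral, this applies with $L=K(\zeta_N)$. It gives the preliminary bound
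$$h(x)\gg\sqrt Q.\tag{4.2}$$

The field $K$ contains $\zeta_M$, so the special cusps are defined over $K$. If $x$ lies in the disc of a special cusp at some finite place, then (4.1) with $L=K$ proves the proposition. We show that this must happen.

Suppose it does not. Let $\mathcal C$ be the set of special cusps $c$ on the component of $x$ such that $x\notin U_c$ at every place of $K$. Each infinite place excludes at most one cusp. Hence
$$\#\mathcal C\ge M\varphi(N)/2-d\ge M\varphi(N)/4.$$
At each place, (2.1) and (2.2) give
$$\sum_cw_c\,g_v(x,c)=\log^+|j(x)|+O(\mathbf 1_\infty).$$
If $x\in U_{c_0}$, the term $c=c_0$ is at least $\log^+|j(x)|-C\kappa_v$, by Lemma 3.2(a). If $x$ lies in no cusp disc, then $\log^+|j(x)|=O(\mathbf 1_\infty)$. Apply Proposition 3.1 to the remaining cusps outside $\mathcal C$. In both cases we obtain
$$N\sum_{c\in\mathcal C}g_v(x,c)\le C\kappa_v.$$
Summing over $v$ and using (2.5) gives $h(x)\ll(N/\varphi(N))\log N$. This contradicts (4.2). ∎

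## 5. The main estimate

For $x,y\in Y(\overline{\mathbb Q})$ and an integer $R\ge1$, put
$$\Sigma_R(x,y)=\sum_{\substack{n\le R\\(n,N)=1}}\ \sum_{\substack{z\in T_nx\\z\ne y}}G(z,y),$$
where points are counted with multiplicity. Write
$$H=h(x)+h(y),\qquad\mathcal L=\log(N+H).$$

**Proposition 5.1.** *If $R\le10^{-4}Q$, then*
$$\Sigma_R(x,y)\ll_\varepsilon Q^\varepsilon R\left(\frac H{\sqrt Q}+N\mathcal L\right).$$

For the proof, set
$$n_2=\left\lfloor\tfrac1{50}\sqrt{Q/R}\right\rfloor\ge2,\qquad n_1=Rn_2,\qquad r=n_1n_2\le Q/2500.$$
For $a\in A\setminus\{0\}$, let $\wp_a$ be the weight two modular form given by the value of the Weierstrass function at $\iota(a)$. Consider the matrix
$$\big(\wp_a(x)^i\,\wp_a(y)^k\big),$$
with rows indexed by $a\in A\setminus\{0\}$ and columns by the pairs $0\le i<n_1$, $0\le k<n_2$. Call $(x,y)$ *degenerate* if its rank is less than $r$.

### 5.1. Non-degenerate pairs

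Choose a set $A_0$ of $r$ rows whose minor $\mathcal D$ is nonzero at $(x,y)$. Regard $\mathcal D(x',y')$ as a modular form in two variables. Its weights are $r(n_1-1)$ and $r(n_2-1)$.

Let $\theta_a$ be the $12N$-th power of the Siegel function attached to $\iota(a)$. It is a unit on $Y$, defined over $\mathbb Q$ and integral over $\mathbb Z[j]$. At a cusp where $\iota(a)=\zeta q^{\pm s_a}$ with $0\le s_a\le\frac12$, its order in $q$ is $6NB_2(s_a)$, where $B_2(s)=s^2-s+\frac16$. For these facts see [KL, Ch. 2]. Define
$$F(x',y')=\frac{\mathcal D(x',y')^{6N}\prod_{a\in A_0}\theta_a(x')^{n_1}\theta_a(y')^{n_2}}{\Delta(x')^{Nr(n_1-1)/2}\,\Delta(y')^{Nr(n_2-1)/2}}.$$
This is a regular function on $Y\times Y$, defined over $\mathbb Q$, and $F(x,y)\ne0$. We estimate its poles, its size and its zeros.

**Poles.** On the Tate curve, $\wp_a=\frac1{12}+O(q^{s_a})$. Replacing $\wp_a(x')$ by $\wp_a(x')-\frac1{12}$ does not change $\mathcal D$. In each term of the expanded determinant, each exponent $i$ occurs $n_2$ times. For all real $s$,
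$$is+n_1B_2(s)\ge\frac{n_1}6-\frac{(n_1-i)^2}{4n_1}.$$
Hence, at any cusp in the first variable,
$$\frac{\operatorname{ord}_qF}{6N}\ge n_2\sum_{i=0}^{n_1-1}\left(\frac{n_1}6-\frac{(n_1-i)^2}{4n_1}\right)-\frac{r(n_1-1)}{12}=-\frac{n_2(n_1+1)}{24}\ge-\frac r{12}.$$
The same holds in the second variable. So in each variable the polar divisor of $F$ is at most $Nr\,j^*(\infty)$.

**Size.** Suppose $|j(x')|$ and $|j(y')|$ are at most $1$, or at most $2$ if $v=\infty$. Scale the differentials so that $\Delta=1$.

The $q$-expansions show that $(12N^2\wp_a)^6/\Delta$ is integral over $\mathbb Z[j]$. So at finite places $|\wp_a|\le|12N^2|^{-1}$ and $|\theta_a|\le1$. At infinity the period $\tau$ lies in a fixed compact set, so $|\wp_a|\ll N^2$ and $|\theta_a|^{1/(12N)}\ll1$. Expanding the determinant gives $\log|F(x',y')|_v\le\beta_v$, where
$$\sum_v\beta_v\ll Nrn_1\log N.$$
Now apply the maximum principle to $F(\cdot,y')/j^{Nr}$ on $|j|\ge1$. For $y'$ in the support of $\nu_v$, we obtain
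$$\log|F(x,y')|_v\le\beta_v+Nr\log^+|j(x)|_v.$$
Apply (2.3) to $F(x,\cdot)$ on the component of $y$, and sum over $v$. The product formula gives
$$G(\operatorname{div}F(x,\cdot),y)\le Nr\,h(x)+CNrn_1\log N.\tag{5.1}$$

**Zeros.** Let $Z$ be the part of $\sum_{n\le R,\,(n,N)=1}T_nx$ on the component of $y$. This divisor is reduced. Indeed, if two isogenies $E_x\to E_z$ of degree at most $R$ agree on $\iota_x(A)$, their difference kills $Q$ points and has degree at most $4R<Q$. So they are equal.

Let $z\in Z$. The isogeny $E_x\to E_z$ induces a rational function $P_1/P_2$ of degree at most $R$ on Weierstrass coordinates. Put $\Phi(U,V)=P_2(U)V-P_1(U)$, and trivialize the Hodge bundle near $z$. Then every $\Phi(\wp_a(x),\wp_a(y'))$ vanishes at $y'=z$.

Among the polynomials with $\deg_U<n_1$ and $\deg_V<n_2$, those divisible by $\Phi^e$ form a subspace of dimension at least $R(n_2-e)^2$, for $1\le e<n_2$. Compute the determinant in a basis adapted to this filtration. It follows that $\mathcal D(x,\cdot)$ vanishes at $z$ to order at least
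$$R\sum_{e=1}^{n_2-1}(n_2-e)^2\ge\frac{Rn_2^3}8=\frac{rn_2}8.$$

In particular $y\notin Z$, and
$$\operatorname{div}F(x,\cdot)=\tfrac34Nrn_2\,Z+Z'-Nr\,j^*(\infty).$$
Here $Z'$ is an effective $\mathbb Q$-divisor of degree at most $Nrm$ that avoids $y$. Proposition 3.1 gives $G(Z',y)\ge-CNr\log N$. Also $G(j^*(\infty),y)=h(y)+O(1)$. Substituting in (5.1),
$$\Sigma_R(x,y)=G(Z,y)\ll\frac H{n_2}+R\log N\ll\sqrt{R/Q}\,H+R\log N.$$
This proves Proposition 5.1 for non-degenerate pairs.

### 5.2. Two lemmas for degenerate pairs

**Lemma 5.2.** *If $(x,y)$ is degenerate, there are an isogeny $\psi:E_x\to E_y$ and an integer $b\ge1$ with*
$$\psi\circ\iota_x=b\,\iota_y,\qquad\deg\psi\le64r,\qquad b^2R\le64r.$$

*Proof.* Let $\Gamma=(\iota_x,\iota_y)(A)\subset E_x\times E_y$. A linear relation among the columns gives a nonzero section of $\mathcal O(2n_1(0))\boxtimes\mathcal O(2n_2(0))$ that vanishes on $\Gamma$. (It vanishes at the origin because $i<n_1$.) Its divisor $\mathcal B$ is ample, and $\mathcal B^2=8r$.

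Let $B$ be an irreducible component of $\mathcal B$, and put $\mu_B=\#(B\cap\Gamma)$. Suppose $B^2>0$. The stabilizer of $B$ in $\Gamma$ has order at most $B^2$, since $B$ descends to the quotient by it. Any other translate of $B$ meets $B$ in at most $B^2$ points. Hence
$$\mu_B^2=\sum_{\gamma\in\Gamma}\#\big(B\cap(B+\gamma)\cap\Gamma\big)\le2Q\,B^2\le\frac Q{4r}(B\cdot\mathcal B)^2,$$
where the last step is the Hodge index theorem. Since $\sum_BB\cdot\mathcal B\le8r$, these components together contain at most $4\sqrt{Qr}\le Q/2$ points of $\Gamma$.

The other components are translates of elliptic subgroups. One of them must satisfy $\mu_B\ge Q(B\cdot\mathcal B)/(16r)$. Translate it to a subgroup $B_0$, and put $s=[\Gamma:\Gamma\cap B_0]=Q/\mu_B$. Let $\pi_1,\pi_2$ be the two projections of $B_0$, with degrees $b_1,b_2$. The inequality becomes
$$s(n_1b_1+n_2b_2)\le8r.$$

In particular $s<Q$, so $B_0$ contains a nonzero point of $\Gamma$. Both coordinates of that point are nonzero, so $\pi_1$ and $\pi_2$ are isogenies. Put $\psi=s\,\pi_2\hat\pi_1$ and $b=sb_1$. Since $s\Gamma\subset B_0$, we have $\psi\iota_x=b\iota_y$. The bounds follow from $sb_1\le8n_2$ and $sb_2\le8n_1$. ∎

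**Lemma 5.3.** *Let $(\mathcal O,\mathfrak m)$ be the ring of integers of a finite extension of $\mathbb Q_p$. Let $\Lambda\ge1$ be an integer, and put $I=\Lambda\mathfrak m$. Let $E,E'$ be elliptic curves over $\mathcal O$, and let $\alpha:E\to E'$ be a nonzero homomorphism over $\mathcal O/I$. Then $\alpha$ kills the reductions of at most $\deg\alpha$ points of $E(\mathcal O)[\Lambda]$. In particular, reduction modulo $I$ is injective on $E(\mathcal O)[\Lambda]$.*

*Proof.* By rigidity, $\alpha$ is an isogeny. Let $e$ be its inseparable degree on the special fibre. The points in question form a group, whose image in the special fibre has order at most $(\deg\alpha)/e$. It remains to show that at most $e$ of them lie in the formal group.

On formal groups, $\alpha$ is a unit times a monic polynomial of degree $e$. Lift this polynomial to a monic $f\in\mathcal O[T]$. If $t_0,\dots,t_e$ were the parameters of distinct such points, Lagrange interpolation would give
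$$1=\sum_i\frac{f(t_i)}{\prod_{k\ne i}(t_i-t_k)}.$$
Each numerator has absolute value less than $|\Lambda|$. Each denominator has absolute value at least $|\Lambda|$, because the product of the parameters of all nonzero $\Lambda$-torsion points of the formal group has absolute value $|\Lambda|$. This is a contradiction. For the last assertion take $\alpha=\mathrm{id}$. ∎

### 5.3. Degenerate pairs

Let $\psi$ and $b$ be as in Lemma 5.2. For $n\le R$,
$$\big(\sqrt{\deg\psi}+2b\sqrt n\big)^2\le576r<Q.\tag{5.2}$$
Let $z\in T_nx$ lie on the component of $y$, with $z\ne y$. Let $\phi:E_x\to E_z$ be the corresponding isogeny, and put $\Lambda=Nbn\deg\psi$. We claim that
$$G(z,y)\le\sum\nolimits_v^*\min(\ell_v(z),\ell_v(y))+C\mathcal L.\tag{5.3}$$
The three curves are isogenous, so at each finite place they have the same potential reduction type. There are three kinds of places.

**Potentially good reduction.** We show that $g_p(z,y)\le C\kappa_p-\log|\Lambda|_p$, with $C$ as in Lemma 3.2(c).

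Let $\mathcal Y$ be the normalization of $\operatorname{Spec}\mathbb Z_{(p)}[j]$ in $Y$. The universal elliptic curve extends to $\mathcal Y$, by pullback from the fine moduli scheme $Y_1(l)$ with $l\in\{5,13\}$ and $l\ne p$. The torsion sections extend because $\mathcal Y$ is normal.

Suppose the inequality fails. Work over a sufficiently large ring $\mathcal O$ as in Lemma 5.3. By Lemma 3.2(c), the points $z,y\in\mathcal Y(\mathcal O)$ agree modulo $I=\Lambda\mathfrak m$. So there is an isomorphism $\eta:(E_z,\iota_z)\to(E_y,\iota_y)$ over $\mathcal O/I$.

The homomorphism $\psi-b\eta\phi$ kills $\iota_x(A)$, and its degree is less than $Q$ by (5.2). By Lemma 5.3 it is zero. Thus $\deg\psi=b^2n$, and $\psi$ kills $\ker(b\phi)$ modulo $I$. Since $\Lambda$-torsion injects modulo $I$, it kills $\ker(b\phi)$ in characteristic zero too.

Hence $\psi=\eta'\circ b\phi$ for an isomorphism $\eta':E_z\to E_y$ lifting $\eta$. Injectivity of torsion now gives $\eta'\iota_z=\iota_y$. So $z=y$, a contradiction.

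**Potentially multiplicative reduction.** We show that
$$g_p(z,y)\le\min(\ell_p(z),\ell_p(y))+C\kappa_p-\log|\Lambda|_p.$$
By Lemma 3.2(b), this is clear unless $z,y$ lie in one disc $U_c$ and $|t_c(z)|=|t_c(y)|$.

The isogeny $\psi\hat\phi$ gives a relation $q_z^{e_1}=q_y^{e_2}$ with $e_1e_2=n\deg\psi$. In the remaining case $e_1=e_2$. So $t_c(z)/t_c(y)$ is a $\Lambda$-th root of unity $\zeta\ne1$. Since $|1-\zeta|\ge|\Lambda|$, the bound again follows from Lemma 3.2(b).

**The infinite place.** Suppose the distance $\rho$ from $z$ to $y$ is at most $1$. Uniformize all three curves by lattices of covolume $1$. There is a real-linear isomorphism $\eta:(E_z,\iota_z)\to(E_y,\iota_y)$ of operator norm $e^{\rho/2}<2$. Its antilinear part has modulus $\sinh(\rho/2)$.

The real-linear map $\alpha=\psi-b\eta\phi$ kills $\iota_x(A)$, so its determinant is an integer divisible by $Q$. By (5.2), $\det\alpha=0$. The linear and antilinear parts of $\alpha$ therefore have equal modulus, and
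$$\|\alpha\|=2b\sqrt n\,\sinh(\rho/2)\ne0.$$

Let $\tau_x,\tau_y$ be the periods in the standard fundamental domain. The lattice of $E_x$ has a basis of vectors of length $\ll(\operatorname{Im}\tau_x)^{1/2}$. The map $\alpha$ sends one of them to a nonzero period of $E_y$, which has length at least $(\operatorname{Im}\tau_y)^{-1/2}$. Consequently
$$\log^+(1/\rho)\ll\log\big(N+\log^+|j(x)|+\log^+|j(y)|\big).$$
This also holds trivially if $\rho>1$. By concavity, the average of the right side over the complex embeddings is at most $\mathcal L$.

Apply Lemma 3.2(d) and sum over all places. Since $\log\Lambda\ll\log N$, we obtain (5.3).

**Summing over a Hecke orbit.** Next we show that
$$\sum_{z\in T_nx}\min(\ell_v(z),\ell_v(y))\le\sigma_0(n)\sqrt n\,\big(\ell_v(x)+\ell_v(y)\big)+C\mathbf 1_\infty\,\sigma_1(n)\log2n.\tag{5.4}$$

Let $v$ be finite. We may assume that $x$ lies in a cusp disc, since otherwise the left side is zero. Each factorization $n=e_1e_2$ gives $e_2$ points $z$ with $q_z^{e_2}=q_x^{e_1}$. Their cusps have the same width as that of $x$, because $(n,N)=1$. So $\ell_v(z)=(e_1/e_2)\ell_v(x)$. The left side of (5.4) is then $\sum_{e_1e_2=n}\min(e_1\ell_v(x),e_2\ell_v(y))$, and the bound follows.

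Let $v=\infty$. The points $z$ are represented by $\tau_z=(e_1\tau_x+k)/e_2$ with $0\le k<e_2$. Let $\lambda_z\ge\operatorname{Im}\tau_z$ be the largest imaginary part in the $\mathrm{SL}_2(\mathbb Z)$-orbit of $\tau_z$. If $\operatorname{Im}\tau_z\ge1$, the width is preserved as before. Otherwise we use $\ell_\infty(z)\le2\pi\lambda_z$. In both cases
$$\ell_\infty(z)\le\frac{e_1}{e_2}\big(\ell_\infty(x)+4\pi\big)+2\pi\big(1+\lambda_z-\operatorname{Im}\tau_z\big).$$
The modular polynomial of $T_n$ has logarithmic height $O(\sigma_1(n)\log2n)$ [Co]. Hence
$$\sum_z\log^+|j(z)|\le\sigma_1(n)\big(\log^+|j(x)|+C\log2n\big).$$
Also $2\pi\lambda_z=\log^+|j(z)|+O(1)$ and $\sum_ze_1/e_2=\sigma_1(n)$. It follows that $\sum_z(\lambda_z-\operatorname{Im}\tau_z)\ll\sigma_1(n)\log2n$. This proves (5.4).

**Conclusion.** Combining (5.3), (5.4) and Lemma 4.1 gives
$$\sum_{z\in T_nx,\ z\ne y}G(z,y)\ll_\varepsilon Q^\varepsilon\left(\frac{\sqrt n\,H}N+n\mathcal L\right).$$
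The left side is zero unless $T_nx$ lies on the component of $y$. This confines $n$ to one residue class modulo $M$. Therefore
$$\Sigma_R(x,y)\ll_\varepsilon Q^\varepsilon\left(1+\frac RM\right)\left(\frac{\sqrt R\,H}N+R\mathcal L\right).$$
Since $R\le Q=MN$ and $N\ge\sqrt Q$, the right side is $\ll Q^\varepsilon R(H/\sqrt Q+N\mathcal L)$. This completes the proof of Proposition 5.1. ∎

### 5.4. A slightly longer range

**Corollary 5.4.** *Let $0<\delta<1/20$. For $R\le Q^{1+\delta}$,*
$$\Sigma_R(x,y)\ll_\delta Q^{4\delta}R\left(\frac H{\sqrt Q}+N\mathcal L\right).$$

*Proof.* Let $l$ be the least power of $5$ with $l\ge10^4Q^\delta$. Let $X'$ be the curve attached to $\mathbb Z/M\times\mathbb Z/Nl$. The natural map $f:X'\to X$ has degree $l^2$, is étale over $Y$, and is bijective on components.

Fix $x'$ above $x$. Then $f$ carries $T_nx'$ to $T_nx$. By (2.2), if $f(z')\ne y$ then
$$G(f(z'),y)=\sum_{f(y')=y}G(z',y').$$
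So $\sum_{f(y')=y}\Sigma_R(x',y')$ equals $\Sigma_R(x,y)$ plus the terms with $f(z')=y$ and $z'\ne y'$. There are at most $R^2l^2$ such terms. By Proposition 3.1 on $X'$, their sum is at least $-CR^2(\log N)/m\ge-CR\log N$. Now apply Proposition 5.1 on $X'$ to each of the $l^2$ points $y'$. ∎

## 6. A Hecke operator that is small on rational points

Let $V=J(\mathbb Q)\otimes\mathbb C$. The height pairing makes it a finite-dimensional Hilbert space.

**Lemma 6.1.** *The $T_n$ with $(n,N)=1$ are commuting normal operators on $V$. Each system of eigenvalues on $V$ is $(a_n(f))$ for a weight two newform $f$, of level dividing $Q$, with $L(f,1)=0$.*

*Proof.* The adjoint of $T_n$ is the transposed correspondence $\langle n\rangle^{-1}T_n$, where $\langle n\rangle(E,\iota)=(E,n\iota)$. This gives the first assertion.

There is a surjection $X_1(Q)\times\mu_M^{\rm prim}\to X$ over $\mathbb Q$, defined as follows. Given $(E,P,\zeta)$, choose $P'\in E[M]$ with Weil pairing $e_M(NP,P')=\zeta$. Then take $E/\langle NP\rangle$ with the images of $P'$ and $P$. This map intertwines $T_n\times(\zeta\mapsto\zeta^n)$ with $T_n$.

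So every system of eigenvalues on $J$ is that of the newform $f$ attached to a twist $f_0\otimes\chi$, where $f_0$ has level dividing $Q$ and $\chi$ is a character modulo $M$. The diamond operators on $X$ depend only on $n$ modulo $N$, so the character of $f_0$ has conductor dividing $N$. By [Sh1, Prop. 3.64], the level of $f$ divides $\operatorname{lcm}(Q,M^2,MN)=Q$.

The congruence $T_p=\mathrm{Frob}_p+p\langle p\rangle\mathrm{Frob}_p^{-1}$ for $p\nmid N$ holds on $X$ just as on $X_1(N)$. By Eichler–Shimura theory, the part of $J$ belonging to the Galois orbit of $f$ is $\mathbb Q$-isogenous to a power of the modular abelian variety $A_f$.

If $L(f,1)\ne0$, the same holds for all conjugates of $f$ [Sh2]. Then $L(A_f,1)\ne0$, and $A_f(\mathbb Q)$ is finite by Kato's theorem [Ka, Cor. 14.3]. Such an $f$ does not occur in $V$. ∎

Fix a smooth non-increasing function $W$ on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $0<\delta<1/20$, put $R_0=Q^{1+\delta}$ and
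$$\Theta=\sum_{(n,N)=1}\frac{W(n/R_0)}n\,T_n.$$

**Proposition 6.2.** *If $Q$ is sufficiently large in terms of $\delta$, then $\Theta$ has norm at most $\frac12$ on $V$.*

*Proof.* By Lemma 6.1 it suffices to bound the eigenvalues. The eigenvalue attached to $f$ is
$$\frac1{2\pi i}\int_{(2)}\widetilde W(s)\,L^{(N)}(f,1+s)\,R_0^s\,ds,$$
where $L^{(N)}$ omits the Euler factors at primes dividing $N$. The Mellin transform $\widetilde W$ decays rapidly on vertical lines. Its only pole is a simple one at $s=0$, and this is cancelled by $L(f,1)=0$.

Move the contour to $\operatorname{Re}s=-\frac12$. On this line the convexity bound gives
$$|L(f,1+s)|\ll_\varepsilon\big(Q(1+|s|)^2\big)^{1/2+\varepsilon}.$$
Removing an Euler factor multiplies this by at most $4$, so removing all of them costs $O_\varepsilon(N^\varepsilon)$. The eigenvalue therefore has modulus $\ll_\varepsilon Q^{1/2+2\varepsilon}R_0^{-1/2}=Q^{2\varepsilon-\delta/2}$. Take $\varepsilon=\delta/8$. ∎

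## 7. Proof of the Theorem

Let $E/K$ be an elliptic curve. After an extension of degree at most $65^2$, we may assume that $E(K)$ has a point of order $65$. Put $d=[K:\mathbb Q]$. Then $E(K)_{\rm tors}\cong A$ for a group $A$ as in §2, of order $Q$. We obtain a point $x_0\in Y(K)$.

If $j(E)$ is an algebraic integer, then $Q\ll d\log2d$ by [HS]. So assume it is not. Fix $0<\delta<1/20$. We may assume that $d\le\sqrt Q$ and that $Q$ is large in terms of $\delta$. Put $h=h(x_0)$. Proposition 4.2 gives
$$h\gg QN/d.\tag{7.1}$$

Let $\mathcal X$ be the Galois orbit of $x_0$, of size $d_0\le d$. Put $D=\sum_{x\in\mathcal X}[x]\in V$. Proposition 6.2 gives $\langle(\Theta-\frac12)D,D\rangle\le0$. Expanded, this says
$$\sum_{x,y\in\mathcal X}\ \sum_{(n,N)=1}c_n\sum_{z\in T_nx}\langle z,y\rangle\le0,\tag{7.2}$$
where $c_1=\frac12$ and $c_n=W(n/R_0)/n$ for $n\ge2$. The sequence $c_n$ is non-negative and non-increasing, and it vanishes for $n\ge R_0$.

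*Terms with $z=y$.* These are all non-negative. By Lemma 4.1 and (7.1), those with $n=1$ already contribute $\gg d_0h$.

*Terms with $z\ne y$.* By (2.4), each satisfies $\langle z,y\rangle\ge-G(z,y)-C/m$. We have $\sum_nc_n\sigma_1(n)/m\ll R_0/m\ll1$. For fixed $x,y\in\mathcal X$, partial summation and Corollary 5.4 give
$$\sum_{(n,N)=1}c_n\sum_{\substack{z\in T_nx\\z\ne y}}G(z,y)=\sum_{R\ge1}(c_R-c_{R+1})\,\Sigma_R(x,y)\ll_\delta Q^{5\delta}\left(\frac h{\sqrt Q}+N\log(N+2h)\right).$$
Here we used $\sum_R(c_R-c_{R+1})R=\sum_nc_n\ll\log Q$.

There are $d_0^2$ pairs $(x,y)$. Inserting both estimates in (7.2) and dividing by $d_0h$, we get
$$1\ll_\delta d\,Q^{5\delta}\left(\frac1{\sqrt Q}+\frac{N\log(N+2h)}h\right).$$
The function $\log(N+2h)/h$ decreases in $h$. So (7.1) and $d\le\sqrt Q$ give
$$\frac{N\log(N+2h)}h\ll\frac{d\log Q}Q\le\frac{\log Q}{\sqrt Q}.$$
Therefore $d\gg_\delta Q^{1/2-6\delta}$. Since $\delta$ can be taken arbitrarily small, the Theorem follows. ∎
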